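# Inference on Treatment Effects in High Dimensions Under Gaussian Designs with Unknown Covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of an average treatment effect, or of a mean with outcomes missing at random, when the number $p$ of confounders exceeds the sample size $n$ and nothing is sparse. The covariates are Gaussian, the outcome regression is linear, and the propensity score follows a single-index model. Existing $\sqrt n$-consistent methods for this regime require the covariance matrix and the link function to be known. We show that neither is needed. Linearizing the propensity score reduces the confounding bias to one scalar, and higher-order cumulants along a weak pilot direction determine that scalar. The resulting estimator is $\sqrt n$-consistent and asymptotically normal whenever $p=O(n)$. We also find the minimax mean squared error in every dimension. It is of order $\min\{1,\,n^{-1}(1+p/n)^k\}$, where $k\ge3$ is the order at which the index becomes visibly non-Gaussian within the treatment arms. Consistent estimation is therefore possible exactly when $p=o(n^{1+1/k})$, and our confidence intervals are valid throughout this range.

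**Keywords:** causal inference, missing data, single-index models, Hermite polynomials, minimax rates

## 1. Introduction and Background

Adjustment for many confounders is a central problem in the analysis of observational data. Standard methods fit an outcome regression and a propensity score, and then correct the bias caused by the fitting errors (Athey et al., 2018; Chernozhukov et al., 2018). Their guarantees require at least one of the two fits to be consistent, usually through sparsity. When $p$ exceeds $n$ and the coefficients are dense, both fits are inconsistent.

The proportional regime $p\asymp n$ has received much recent attention. Yadlowsky (2022) and Jiang et al. (2025) analyzed classical estimators when $p$ is small enough for least squares to be defined. Celentano and Wainwright (2023) constructed a consistent estimator for $p>n$. They assume a Gaussian design, a linear outcome model, a known propensity link, and a covariance matrix $\Sigma$ that is known or estimable in operator norm. Chen et al. (2024) obtained $\sqrt n$-consistency and asymptotic normality by a method of moments. They also use known links, and their $\sqrt n$ guarantees dispense with knowledge of $\Sigma$ only when the sample covariance matrix is invertible. To our knowledge, the case of unknown $\Sigma$ and $p>n$ has remained open.

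Results for related functionals suggest a negative answer. With unknown $\Sigma$, the explained variation in a linear model cannot be estimated consistently once $p\gg n^{1+\varsigma}$ for some fixed $\varsigma>0$ (Verzelen and Gassiat, 2018). Kong and Valiant (2018) showed that it can be estimated, slowly, when $p$ is only slightly larger than $n$. Lu (2026) finds that the $\sqrt n$ rate is in general out of reach for a linear functional of a dense regression vector when $p>n$.

In this paper we show that the answer for a binary treatment is positive, even when the link is also unknown, and we determine the optimal rate for all $n$ and $p$. We observe independent copies of $(x,a,y)$, where $x\sim N(m,\Sigma)$ in $\mathbf R^p$, $a\in\{0,1\}$, and

$$\mathbf P(a=1\mid x)=\pi(s),\qquad s:=\langle x-m,\tau\rangle,\qquad \|\Sigma^{1/2}\tau\|_2=1,\tag{1}$$

$$\mathbf E[y\mid x,a=\ell]=\mu_\ell+\langle x-m,\beta_\ell\rangle,\qquad \ell=0,1.\tag{2}$$

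All of $m,\Sigma,\tau,\beta_0,\beta_1$ and $\pi:\mathbf R\to[0,1]$ are unknown. Our target is $\theta:=\mu_1-\mu_0$, which is the average treatment effect under unconfoundedness. If $a$ indicates whether $y$ is observed, the target is $\mu_1$.

**Notation.** Let $e:=y-\mathbf E[y\mid x,a]$. We write $\mathbf P_\ell$ and $\mathbf E_\ell$ for probability and expectation given $a=\ell$, and $\kappa_{j,\ell}$ for the $j$-th cumulant of $s$ under $\mathbf P_\ell$. The standard normal density is $\varphi$, and $\mathrm{He}_j$ is the monic Hermite polynomial of degree $j$. The letters $c,C$ denote positive constants that do not depend on $n$ or $p$.

Our starting point is the idea that Eftekhari et al. (2021), following Brillinger (1982), used for inference on the coordinates of a sparse index. Under a Gaussian design, a single-index response is a linear function of $x$ plus an error uncorrelated with $x$, whatever the link. For the treatment this reads

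$$\operatorname{Cov}(a,x)=\mathbf E[as]\,\Sigma\tau.\tag{3}$$

Hence the two arms differ in mean along one direction only. Those authors went on to reduce variance by expanding the link in Hermite polynomials. The identity behind that step says that if $t$ is a standardized linear function of $x$ with correlation $\rho$ to $s$, then

$$\mathbf E[a\,\mathrm{He}_j(t)]=\rho^j\,\mathbf E[a\,\mathrm{He}_j(s)].\tag{4}$$

They work with a consistent pilot, so that $\rho\to1$. We use the fact that (4) is exact for every $\rho$: a poor pilot damps the Hermite coefficients of the link but does not otherwise distort them. Two questions arise.

- Can this information replace knowledge of $\Sigma$ and give $\sqrt n$ inference when $p>n$?
- How large can $p$ be, and is the resulting rate the best possible?

Section 2 answers the first question. Section 3 answers the second with matching upper and lower bounds. The proofs are in the appendices.

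## 2. Inference when $\Sigma$ is Unknown

### 2.1 Background on Cumulant Estimators

Geary (1942) estimated the slope in an errors-in-variables model by a ratio of higher-order cumulants. This requires a non-Gaussian latent regressor (see also Reiersøl, 1950). Heckman's (1979) selection correction can likewise be identified by nonlinearity alone. Guo et al. (2022) and Shuai et al. (2023) use nonlinearity or non-Gaussianity of a treatment to deal with unmeasured confounding.

In our problem every confounder is measured, but $s$ is effectively latent because $\tau$ cannot be estimated. Selection into an arm makes $s$ non-Gaussian and leaves the rest of $x$ Gaussian. Geary's ratio can therefore be applied to almost any linear score.

Fix an integer $K\ge3$ and a linear function $t$ of $x$. Let $U_\ell=(U_{\ell j})_{j=3}^K$ be the cumulants of $t$ under $\mathbf P_\ell$. Let $V_\ell=(V_{\ell j})_{j=3}^K$ be the joint cumulants under $\mathbf P_\ell$ of one copy of $y$ and $j-1$ copies of $t$.

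**Proposition 1.** *Suppose that $\rho:=\operatorname{Cov}(t,s)\neq0$, and put $\lambda_\ell:=\operatorname{Cov}(\langle x,\beta_\ell\rangle,s)/\rho$. Then*

$$U_{\ell j}=\rho^j\kappa_{j,\ell},\qquad V_\ell=\lambda_\ell U_\ell,\qquad \mathbf E_\ell t-\mathbf Et=\rho\,\mathbf E_\ell s,$$

$$\mu_\ell=\mathbf E_\ell y-\lambda_\ell(\mathbf E_\ell t-\mathbf Et).\tag{5}$$

The first equality is the cumulant form of (4). Equation (5) says that the confounding bias is a multiple of the imbalance in the single score $t$. The multiple can be read off from $V_\ell=\lambda_\ell U_\ell$ whenever $U_\ell\neq0$.

### 2.2 Inference on $\theta$

Suppose that $2n$ observations are available.

> **Algorithm 1: Cumulant Estimator with Unknown $\Sigma$.** The input is an integer $K\ge3$.
>
> 1. On the first $n$ observations, compute the sample covariance matrix $\hat\Sigma$ and
> $$\check\tau:=\frac1n\sum_{i=1}^n(a_i-\bar a)x_i,\qquad \hat\tau:=\frac{\check\tau}{\|\check\tau\|_2\,(\operatorname{tr}\hat\Sigma/p)^{1/2}}.$$
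> 2. On the remaining observations, set $t_i:=\langle x_i,\hat\tau\rangle$, with mean $\bar t$.
> 3. In arm $\ell$ of these observations, compute the means $\bar y_\ell,\bar t_\ell$ and the empirical cumulants $\hat U_\ell,\hat V_\ell$. Set
> $$\hat\mu_\ell:=\bar y_\ell-\frac{\langle\hat U_\ell,\hat V_\ell\rangle}{\|\hat U_\ell\|_2^2}\,(\bar t_\ell-\bar t).$$
> 4. Return $\hat\theta:=\hat\mu_1-\hat\mu_0$, or $0$ if any of these quantities is undefined.

Only the trace of $\hat\Sigma$ is used, so the cost is $O(np)$ for fixed $K$. Let $Z_i$ collect the variables $\mathbf 1\{a_i=\ell\}t_i^j$ for $0\le j\le K$ and $\mathbf 1\{a_i=\ell\}y_it_i^j$ for $0\le j\le K-1$, with $\ell=0,1$. Then $\hat\theta=\Psi(\bar Z)$ for a rational function $\Psi$. We use the delta-method variance estimate

$$\hat\nu^2:=\frac1n\sum_{i=n+1}^{2n}\langle\nabla\Psi(\bar Z),Z_i-\bar Z\rangle^2.$$

**Definition 2.** *For an integer $k\ge3$ and constants $c_0>0$, $L>1$, $M>0$, let $\mathcal P_k$ be the set of laws that follow (1) and (2) and satisfy:*

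1. $\lambda_{\max}(\Sigma)/\lambda_{\min}(\Sigma)\le L$.
2. $|\mathbf E[as]|\ge c_0$.
3. $\max_{3\le j\le k}|\kappa_{j,\ell}|\ge c_0$ *for* $\ell=0,1$.
4. $|\mu_\ell|\le M$ *and* $\|\Sigma^{1/2}\beta_\ell\|_2\le M$ *for* $\ell=0,1$, *and* $\mathbf Ee^4\le M^4$.

**Theorem 3.** *Let $K\ge k$ and $p=o(n^{1+1/k})$. Consider any sequence of laws in $\mathcal P_k$ with $\mathbf E[e^2\mid x,a]\ge\underline\sigma^2$ for a constant $\underline\sigma>0$. Then*

$$\frac{\sqrt n(\hat\theta-\theta)}{\hat\nu}\to_d N(0,1),\qquad \hat\nu=O_p\big((1+p/n)^{k/2}\big).$$

*In particular, if $p=O(n)$, then $\hat\theta$ is $\sqrt n$-consistent and $\hat\theta\pm z_{\alpha/2}\hat\nu/\sqrt n$ has asymptotic coverage $1-\alpha$.*

**Discussion of the Assumptions.**

1. No sparsity is imposed on $\tau$, $\beta_\ell$, $\Sigma$ or $\Sigma^{-1}$. Assumption 1 serves only to produce a pilot that is correlated with the index.
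2. Assumption 2 requires the treatment to depend on the covariates to a non-negligible degree. Chen et al. (2024) use a comparable lower bound on the norm of the regression coefficients. The method is not intended for nearly randomized treatments.
3. Assumption 3 quantifies the non-Gaussianity created by selection. For the usual links it follows from assumption 2, as the next result shows.

**Proposition 4.** *For each $c_0>0$ there are $k\ge3$ and $c_0'>0$ with the following property. If $|\mathbf E[as]|\ge c_0$, and $\pi$ is monotone or takes values in $[c_0,1-c_0]$, then $\max_{3\le j\le k}|\kappa_{j,\ell}|\ge c_0'$ for $\ell=0,1$.*

**Examples.**

- (Monotone links.) Proposition 4 covers logistic and complementary log-log propensities, as well as discontinuous links. For $p=O(n)$, Theorem 3 thus gives $\sqrt n$ inference uniformly over all monotone links satisfying assumption 2, with $K$ depending only on $c_0$.
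- (Probit.) Let $\pi(s)=\Phi(\alpha_0+\alpha_1s)$ with $\alpha_1\ne0$. Up to a constant, the cumulant generating function of $s$ under $\mathbf P_1$ is $u^2/2+\log\Phi\big((\alpha_0+\alpha_1u)/\sqrt{1+\alpha_1^2}\big)$. Since $(\log\Phi)'''>0$ (Sampford, 1953), we have $\kappa_{3,1}\ne0$. The same holds in the control arm. Thus $k=3$, and Theorem 3 applies for $p=o(n^{4/3})$.

**Remark 5.** Theorem 3 and the results of Section 3 also hold for $\mu_1$, with $\hat\mu_1$ in place of $\hat\theta$ and the same proofs. The outcomes with $a=0$ are then not used, and assumption 3 is needed only for $\ell=1$.

### 2.3 A Pilot Direction

By (3), $\check\tau$ is a noisy version of a multiple of $\Sigma\tau$. A closely related moment estimator appears in Celentano and Wainwright (2023). We need only that the resulting score is correlated with $s$.

**Proposition 6.** *Under assumptions 1 and 2, with probability at least $1-C/n$,*

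$$\frac1{2L}\le\hat\tau^T\Sigma\hat\tau\le2L,\qquad |\tau^T\Sigma\hat\tau|\ge c\,(1+p/n)^{-1/2}.\tag{6}$$

## 3. Optimality in All Dimensions

A cumulant of order $k$ is damped by the $k$-th power of the pilot correlation, which by (6) is at least of order $(1+p/n)^{-1/2}$. This leads to the squared rate

$$r_k(n,p):=\min\Big\{1,\ \frac1n\Big(1+\frac pn\Big)^k\Big\}.$$

**Theorem 7.** *Let $K\ge k$, and let $\tilde\theta$ be $\hat\theta$ truncated to $[-2M,2M]$. For all $n\ge2$ and $p\ge1$,*

$$\sup_{\mathcal P_k}\mathbf E(\tilde\theta-\theta)^2\le C\,r_k(n,p).$$

No other procedure can improve on this rate.

**Theorem 8.** *Fix $k\ge3$ and $L>1$. If $c_0$ is small enough and $M$ is large enough, depending on $k$ and $L$, then there are $c>0$ and $n_0$ such that for all $n\ge n_0$ and $p\ge1$,*

$$\inf_{\check\theta}\ \sup_{\mathcal P_k}\ \mathbf P\Big(|\check\theta-\theta|\ge c\sqrt{r_k(n,p)}\Big)\ge\frac14.$$

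*The infimum is over all estimators. The bound remains true if $m=0$ is known and $\pi$ is restricted to be smooth, increasing, and bounded away from $0$ and $1$.*

**Corollary 9.** *For such $c_0$ and $M$, the minimax mean squared error over $\mathcal P_k$ is of order $r_k(n,p)$. Uniformly $\sqrt n$-consistent estimation is possible if and only if $p=O(n)$. Uniformly consistent estimation is possible if and only if $p=o(n^{1+1/k})$.*

**Remark 10.** Algorithm 1 attains the optimal rate for every $k\le K$ without knowing $k$. The role of $k$ resembles that of the information exponent in learning a single index (Dudeja and Hsu, 2018; Ben Arous et al., 2021). Here, however, the first Hermite coefficient is nonzero, and the threshold is statistical rather than computational.

The proof of Theorem 8 hides a low-rank perturbation in $\Sigma$, in the spirit of the moment-matching bounds of Verzelen and Gassiat (2018) and Kong and Valiant (2018). Binary treatments require two further devices. A conjugate prior makes a latent index exactly Gaussian given the design matrix. A $k$-fold integration by parts then shows that changes to the link and the outcome law are hard to detect if they preserve the Hermite coefficients of degree less than $k$.

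## 4. Conclusions

When the confounders are Gaussian and affect treatment through a single index, $\sqrt n$ inference on the average treatment effect is possible at every fixed ratio $p/n$. It requires neither sparsity nor knowledge of the covariance or the link. The precise limit on the dimension is $n^{1+1/k}$, which is $n^{4/3}$ when the third cumulants do not vanish.

These conclusions have limits. The estimator attributes all non-Gaussianity within an arm to selection, so Gaussianity of $x$ is used in an essential way. The lower bound uses the freedom in the link and in the conditional law of $e$. Faster rates for $p\gg n$ may be possible if either is known. We have also not determined the optimal constant in the variance. Extensions to non-Gaussian designs and nonlinear outcome models remain open.

## Appendix A. Tail Bounds

We use two standard facts.

**(T1)** (Davidson and Szarek, 2001, Theorem II.13.) Let $n\le q$ and $u>0$. With probability at least $1-2e^{-u^2/2}$, all singular values of an $n\times q$ standard Gaussian matrix lie within $\sqrt n+u$ of $\sqrt q$.

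**(T2)** (Wainwright, 2019, Example 2.11.) For $0<u<q$, $\mathbf P(|\chi^2_q-q|\ge u)\le2e^{-u^2/(8q)}$.

Since $\mathbf E[as]=-\mathbf E[(1-a)s]$, assumption 2 and the Cauchy–Schwarz inequality also give

$$\mathbf P(a=\ell)\ge c_0^2,\qquad |\mathbf E_\ell s|\ge c_0,\qquad \ell=0,1.\tag{7}$$

## Appendix B. Proofs of the Upper Bounds

### B.1 Proof of Proposition 1

Write $t-\mathbf Et=\rho s+t'$ and $\langle x-m,\beta_\ell\rangle=\lambda_\ell\rho s+r'$. The pair $(t',r')$ is centered Gaussian and independent of $s$. By (1), it is independent of $(s,a)$. Under $\mathbf P_\ell$ it therefore remains centered Gaussian and independent of $s$. Taking means gives

$$\mathbf E_\ell t-\mathbf Et=\rho\,\mathbf E_\ell s,\qquad \mathbf E_\ell y=\mu_\ell+\lambda_\ell\rho\,\mathbf E_\ell s,$$

and (5) follows.

The cumulant $V_{\ell j}$ depends on $y$ only through the moments $\mathbf E_\ell[yt^i]$, so we may replace $y$ by $\mathbf E[y\mid x,a]$. Cumulants add over independent summands, and Gaussian cumulants of order $j\ge3$ vanish. Hence $U_{\ell j}=\rho^j\kappa_{j,\ell}$ and $V_{\ell j}=\lambda_\ell\rho^j\kappa_{j,\ell}$. ∎

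### B.2 Proof of Proposition 4

The hypotheses are invariant under $\pi\mapsto1-\pi$, so it suffices to treat $\ell=1$. If the claim fails, there are admissible links $\pi_i$ with $\max_{3\le j\le i}|\kappa_{j,1}|\le1/i$.

The nondecreasing links, the nonincreasing links, and the links with values in $[c_0,1-c_0]$ form three bounded, closed, convex subsets of $L^2(\varphi)$. A subsequence therefore converges weakly to a link $\pi$ in one of these sets. All integrals $\int s^j\pi_i\varphi$ converge along this subsequence, and (7) holds along it. Thus $|\mathbf E[\pi(s)s]|\ge c_0$, and the density proportional to $\pi\varphi$ has no cumulants of order three or higher.

This density has a finite moment generating function, so it is Gaussian. Hence $\pi$ is almost everywhere the exponential of a polynomial of degree at most two. A bounded function of this form that is monotone, or bounded away from zero, is constant. This contradicts $\mathbf E[\pi(s)s]\ne0$. ∎

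### B.3 Proof of Proposition 6

The assertion is invariant under rescaling $x$, so assume $\lambda_{\max}(\Sigma)=1$. The trace of $\hat\Sigma$ has mean $\operatorname{tr}\Sigma$ and variance at most $2(\operatorname{tr}\Sigma)^2/(n-1)$. With probability at least $1-C/n$ it is therefore within a factor of two of its mean. Since $\|\hat\tau\|_2^2=p/\operatorname{tr}\hat\Sigma$, the first part of (6) follows.

Next, $\tau^T\Sigma\check\tau$ is the sample covariance of $a$ and the Gaussian variable $\tau^T\Sigma x$, whose variance is at most one. This sample covariance has variance at most $C/n$. By (3), its mean is $(1-1/n)\mathbf E[as]\|\Sigma\tau\|_2^2$, and $\|\Sigma\tau\|_2^2\ge1/L$. Thus $|\tau^T\Sigma\check\tau|\ge c_0/(4L)$ with probability at least $1-C/n$.

Finally, decompose $\Sigma^{-1/2}(x_i-m)=s_i\Sigma^{1/2}\tau+z_i$. Here $z_i$ is standard Gaussian on the orthogonal complement of $\Sigma^{1/2}\tau$ and is independent of $(s_i,a_i)$. Using $\sum_i(a_i-\bar a)^2\le n/4$, we obtain

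$$\|\Sigma^{1/2}\check\tau\|_2^2\le\|\Sigma^{-1/2}\check\tau\|_2^2\le\frac1{4n}\Big(\sum_{i=1}^ns_i^2+\chi^2_{p-1}\Big),$$

where the last variable is independent of the $s_i$. The right side is at most $1+p/n$ with probability at least $1-C/n$. Since

$$\tau^T\Sigma\hat\tau=(\hat\tau^T\Sigma\hat\tau)^{1/2}\,\frac{\tau^T\Sigma\check\tau}{\|\Sigma^{1/2}\check\tau\|_2},$$

the second part of (6) follows. ∎

### B.4 Proofs of Theorems 3 and 7

Condition on the first subsample and assume that (6) holds. Adding a constant to all $t_i$ does not change $\hat\theta$. It does not change $\hat\nu$ either, because $\langle\nabla\Psi(\bar Z),Z_i-\bar Z\rangle$ is the derivative of the estimator as weight is moved to observation $i$. We may therefore take $\mathbf Et=0$.

By Hölder's inequality, $Z$ has bounded third moments. Put $z_0:=\mathbf EZ$ and $D:=\|\bar Z-z_0\|_2$, so that $\mathbf ED^2\le C/n$.

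**Step 1: Derivative bounds.** Fix an arm and suppress its index. View $\bar y_\ell$, the gap $g:=\bar t_\ell-\bar t$, and the cumulant vectors $U,V$ as functions of the moment vector $z$. By (7), their first and second derivatives are bounded on a ball of fixed radius about $z_0$. Define

$$\eta:=\|U(z_0)\|_2,\qquad \gamma:=(1+|\lambda|)\,|\rho|/\eta.$$

We have $|\rho|\le C$ and $|\lambda\rho|\le M$. Proposition 1, assumption 3 and (7) then give

$$c|\rho|^k\le\eta\le C|\rho|^3,\qquad c|\rho|\le|g(z_0)|\le C|\rho|,\qquad \gamma\le C/\eta,\qquad 1+|\lambda|\le C\rho^2\gamma.\tag{8}$$

Let $R:=V-\lambda U$ and $N:=gU/\|U\|_2^2$. The function that defines $\hat\mu_\ell$ is

$$\Psi_\ell=(\bar y_\ell-\lambda g)-\langle N,R\rangle.\tag{9}$$

By Proposition 1, $R(z_0)=0$ and $\Psi_\ell(z_0)=\mu_\ell$.

On the ball $\|z-z_0\|_2\le c\eta$, for a small enough $c$, we have $\|U\|_2\ge\eta/2$ and $|g|\le C|\rho|$. Hence on this ball, for $i=0,1,2$,

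$$\|\nabla^iN\|\le C|\rho|\,\eta^{-1-i},\qquad \|\nabla^iR\|\le C(1+|\lambda|)\,\eta^{1-i}.$$

The product rule and (8) yield

$$\|\nabla\Psi_\ell\|\le C\gamma,\qquad \|\nabla^2\Psi_\ell\|\le C\gamma/\eta\qquad\text{for }\|z-z_0\|_2\le c\eta.\tag{10}$$

**Step 2: Proof of Theorem 7.** On the event $D\le c\eta$, (8) and (10) give $|\hat\mu_\ell-\mu_\ell|\le CD/\eta$. The complementary event has probability at most $C/(n\eta^2)$. Truncation cannot increase the error, and the truncated error is at most $4M$. Applying these facts to both arms bounds the conditional mean squared error by

$$\frac{C}{n\rho^{2k}}\le\frac Cn\Big(1+\frac pn\Big)^k.$$

Failure of (6) contributes at most $C/n$. This proves Theorem 7. ∎

**Step 3: A lower bound on the variance.** Restore the arm indices and put $\Gamma:=\gamma_0+\gamma_1$. Let $\phi:=\langle\nabla\Psi(z_0),Z-z_0\rangle$ and $\nu^2:=\mathbf E\phi^2$. We claim that

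$$\nu\ge c\,\Gamma.\tag{11}$$

Let $\rho_0>0$ be a small constant, to be chosen below.

Suppose first that $|\rho|\ge\rho_0$. Then $\Gamma\le C$ by (8). On the event $a=1$, the coefficient of $y$ in $\phi$ is a polynomial $w(t)$. Adding a constant to the treated outcomes adds the same constant to $\Psi$, and differentiating this identity gives $\mathbf E[a\,w(t)]=1$. Conditioning on $(x,a)$, we obtain

$$\nu^2\ge\underline\sigma^2\,\mathbf E[a\,w(t)^2]\ge\underline\sigma^2,$$

which gives (11).

Now suppose that $|\rho|<\rho_0$. By (8), the terms $\bar y_\ell-\lambda_\ell g_\ell$ in (9) contribute at most $C\rho_0^2\Gamma$ to the $L^2$ norm of $\phi$. Since $R_\ell(z_0)=0$, the term $\langle N_\ell,R_\ell\rangle$ contributes, up to sign,

$$\phi_\ell=\frac{g_\ell(z_0)}{\eta_\ell}\,\frac{\mathbf 1\{a=\ell\}}{\mathbf P(a=\ell)}\,(A_\ell-\lambda_\ell B_\ell).$$

Here $A_\ell$ and $B_\ell$ are linear combinations of the influence functions, under $\mathbf P_\ell$, of the cumulants $V_{\ell j}$ and $U_{\ell j}$, respectively. Both use the unit vector of coefficients $U_\ell(z_0)/\eta_\ell$.

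The influence function of $U_{\ell j}$ is a monic polynomial of degree $j$ in $t$. That of $V_{\ell j}$ is $y$ times a monic polynomial of degree $j-1$, plus a polynomial in $t$. All coefficients are bounded. By triangularity, both $B_\ell$ and the coefficient of $y$ in $A_\ell$ are polynomials whose coefficient vectors have norm at least $c$.

The laws of $t$ under $\mathbf P_\ell$ have uniformly bounded densities and uniformly bounded moments of each order. By weak compactness, their moment matrices of order $K$ are uniformly positive definite. It follows that $\mathbf E_\ell B_\ell^2\ge c$. Conditioning on $x$ also gives $\mathbf E_\ell(A_\ell-\lambda_\ell B_\ell)^2\ge c\,\underline\sigma^2$.

Since $\mathbf E_\ell A_\ell^2\le C$, we may use the first of these bounds for large $|\lambda_\ell|$ and the second for bounded $|\lambda_\ell|$. Together they give

$$\mathbf E_\ell(A_\ell-\lambda_\ell B_\ell)^2\ge c\,(1+|\lambda_\ell|)^2.$$

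By (8), $\|\phi_\ell\|_{L^2}\ge c\gamma_\ell$. The variables $\phi_0$ and $\phi_1$ have disjoint supports, so $\nu\ge c\Gamma-C\rho_0^2\Gamma$. These constants do not depend on $\rho_0$, and a small $\rho_0$ proves (11).

**Step 4: Proof of Theorem 3.** By (6), (8) and $p=o(n^{1+1/k})$, we have $\sqrt n\,\eta_\ell\to\infty$. Thus $D/\eta_\ell=o_p(1)$, and (10) gives

$$\sqrt n(\hat\theta-\theta)=\frac1{\sqrt n}\sum_{i=n+1}^{2n}\phi_i+o_p(\Gamma),\qquad \|\nabla\Psi(\bar Z)-\nabla\Psi(z_0)\|=o_p(\Gamma).$$

By (10) and (11), $\phi/\nu$ has a bounded third moment, so the Berry–Esseen theorem applies to the sum. The sample covariance matrix of the $Z_i$ is consistent, uniformly over laws with bounded third moments. Hence $\hat\nu^2-\nu^2=o_p(\Gamma^2)$, and so $\hat\nu/\nu\to_p1$.

Finally, $\nu\le C\Gamma\le C(1+p/n)^{k/2}$. All of these bounds are uniform over pilots satisfying (6), which holds with probability tending to one. ∎

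## Appendix C. Proof of the Lower Bound

In this appendix $n$ denotes the total sample size, which changes $r_k$ only by a constant factor. For a function $g$ on $\mathbf R$, write $[g]_j:=\int g\,\mathrm{He}_j\,\varphi$. If $g$ and $g'$ are bounded, then

$$[g']_j=[g]_{j+1},\qquad [u\mapsto ug(u)]_j=[g]_{j+1}+j[g]_{j-1}.\tag{12}$$

### C.1 Two Lemmas

The functions $\mathrm{He}_j\varphi$ are linearly independent on $[-1,1]$. We can therefore fix smooth functions $\psi_0,\dots,\psi_k$, supported in $[-1,1]$, such that $[\psi_i]_j=\mathbf 1\{i=j\}$ for $0\le i,j\le k$.

**Lemma 11.** *There are constants $q_*,\kappa_*>0$ and a smooth function $q$ with $0<\inf q\le\sup q<1/2$ and $0<q'\le C$, such that*

$$[q]_j=q_*\quad(0\le j<k),\qquad [q]_k=q_*(1+\kappa_*).$$

*The density proportional to $q\varphi$ has $k$-th cumulant $\kappa_*$. The density proportional to $(1-q)\varphi$ has a nonzero third cumulant.*

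*Proof.* Let $g_T(u):=\exp\{T\tanh(u/T)-1/2\}$. As $T\to\infty$, dominated convergence gives $[g_T]_j\to[e^{u-1/2}]_j=1$. Set

$$q:=q_*\Big(g_T+\sum_{j=0}^k(1-[g_T]_j)\psi_j+\kappa_*\psi_k\Big).$$

This function has the stated coefficients. On $[-1,1]$, both $g_T$ and $g_T'$ are bounded below uniformly in $T\ge1$. For large $T$ and small $\kappa_*$, the corrections are small in $C^1$, so $\inf q>0$ and $q'>0$. A small $q_*$ ensures $\sup q<1/2$.

The generating function of the Hermite polynomials gives

$$\int q(u)e^{vu}\varphi(u)\,du=e^{v^2/2}\sum_{j\ge0}[q]_j\frac{v^j}{j!}=q_*e^{v^2/2}\Big(e^v+\kappa_*\frac{v^k}{k!}+O(v^{k+1})\Big).$$

Taking logarithms shows that the $k$-th cumulant is $\kappa_*$. The same expansion shows that the third cumulant for $(1-q)\varphi$ is $-[q]_3+O(q_*^2)$. This is nonzero for small $q_*$. ∎

**Lemma 12.** *Let $f\sim N(0,V)$ in $\mathbf R^n$. Suppose that $B:=I-V^{-1}$ satisfies*

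$$\|B\|_{\rm op}\le\min\{C_1\varepsilon,1/2\},\qquad \max_i|B_{ii}|\le C_1\varepsilon^2.$$

*For $h=0,1$, let $\omega_{h0},\dots,\omega_{h3}$ be continuous functions on $\mathbf R$ that sum to one and are bounded below by $1/C_1$. Assume that the differences $\Delta_j:=\omega_{1j}-\omega_{0j}$ satisfy*

$$\Delta_3=0,\qquad |\Delta_j|\le C_1\delta,\qquad [\Delta_j]_i=0\quad\text{for }i<k.$$

*Given $f$, draw independent labels with $\mathbf P(J_i=j\mid f)=\omega_{hj}(f_i)$. Let $O$ consist of all the labels, together with those $f_i$ for which $J_i=3$. Then the laws of $O$ for $h=0$ and $h=1$ are within $C\sqrt n\,\delta\varepsilon^k$ in total variation, where $C$ depends only on $C_1$ and $k$.*

*Proof.* Define

$$H_j(u):=\int_{-\infty}^u\frac{(u-v)^{k-1}}{(k-1)!}\Delta_j(v)\varphi(v)\,dv=-\int_u^\infty\frac{(u-v)^{k-1}}{(k-1)!}\Delta_j(v)\varphi(v)\,dv.$$

The two expressions agree because $\Delta_j$ is orthogonal to polynomials of degree less than $k$. We have $H_j^{(k)}=\Delta_j\varphi$, $H_3=0$ and $\sum_jH_j=0$. Using the first expression for $u\le0$ and the second for $u\ge0$ shows that $|H_j^{(i)}|\le C\delta\varphi$ for $0\le i\le k$.

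The density of $f$ is $\Lambda(f)\prod_i\varphi(f_i)$, where $\Lambda(f)\propto\exp(f^TBf/2)$. For $r\in[0,1]$, put $\omega_{rj}:=\omega_{0j}+r\Delta_j$. The corresponding density of $O$ is

$$P_r(O)=\int\Lambda(f)\prod_{i=1}^n\omega_{rJ_i}(f_i)\varphi(f_i)\prod_{i:J_i\ne3}df_i.$$

Differentiate in $r$. In the $i$-th resulting term, the $i$-th factor is replaced by $H_{J_i}^{(k)}(f_i)$. This term vanishes if $J_i=3$. Otherwise we integrate by parts $k$ times in $f_i$, and the boundary terms vanish because $\|B\|_{\rm op}\le1/2$. We obtain

$$\frac{\partial_rP_r(O)}{P_r(O)}=(-1)^k\,\mathbf E_r\Big[\sum_{i=1}^ng_i\frac{\partial_i^k\Lambda(f)}{\Lambda(f)}\,\Big|\,O\Big],\qquad g_i:=\frac{H_{J_i}(f_i)}{\omega_{rJ_i}(f_i)\varphi(f_i)}.$$

Given $f$, the $g_i$ are independent and bounded by $C\delta$. They have conditional mean zero because $\sum_jH_j=0$. Jensen's inequality therefore gives

$$\mathbf E_r\Big(\frac{\partial_rP_r}{P_r}\Big)^2\le C\delta^2\sum_{i=1}^n\mathbf E\Big(\frac{\partial_i^k\Lambda}{\Lambda}\Big)^2.$$

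The ratio $\partial_i^k\Lambda/\Lambda$ is a fixed linear combination of the terms $B_{ii}^l(Bf)_i^{k-2l}$ with $0\le l\le k/2$. Since $V\preceq2I$, the Gaussian variable $(Bf)_i$ has variance at most $C\varepsilon^2$. The right side is thus at most $Cn\delta^2\varepsilon^{2k}$.

The total variation distance is at most $\frac12\int_0^1\mathbf E_r|\partial_rP_r/P_r|\,dr$, which completes the proof. ∎

### C.2 Proof of Theorem 8

Let $C_0$ be a large constant and $c_1$ a small one. We first treat the range $C_0n\le p\le n^{1+1/k}$. Put

$$\varepsilon:=\sqrt{n/p},\qquad \delta:=c_1n^{-1/2}\varepsilon^{-k}\le c_1.$$

We construct two priors, indexed by $h=0,1$, under which $\theta=h\delta$. In Steps 1–5, the constants $C$ do not depend on $C_0$ or $c_1$.

**Step 1: A prior on the covariance.** Fix distinct constants $b_1,\dots,b_k\ge2k/(L-1)$. Let $X\in\mathbf R^{n\times p}$ and $W=(w_1,\dots,w_k)\in\mathbf R^{p\times k}$ have joint density proportional to

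$$\exp\Big(-\frac12\|X\|_F^2-\frac12\|XW\|_F^2-\frac p2\sum_{j=1}^kb_j\|w_j\|_2^2\Big).$$

Given $W$, the rows $x_i$ of $X$ are independent $N(0,\Sigma)$ vectors with $\Sigma:=(I+WW^T)^{-1}$. Given $X$, the $w_j$ are independent $N(0,(X^TX+pb_jI)^{-1})$ vectors. Both priors use the marginal law of $W$.

Given $X$, the variable $\|w_j\|_2^2$ is stochastically dominated by $\chi_p^2/(pb_j)$. By (T2), $\|W\|_F^2\le L-1$ with probability $1-o(1)$. On this event the spectrum of $\Sigma$ lies in $[1/L,1]$.

Let $G:=XX^T/p$. We have $\Pi\preceq\Sigma\preceq I$, where $\Pi$ is the projection onto the orthogonal complement of the columns of $W$. Given $W$, the matrix $XX^T$ therefore lies between two standard Wishart matrices, with $p-k$ and $p$ degrees of freedom. Apply (T1) with $u=\sqrt n$, and (T2) with $u=n$ and a union bound. Since $n^2/p\ge n^{2/3}$, the event

$$\mathcal G:=\Big\{\|G-I\|_{\rm op}\le C\varepsilon,\ \ \max_i|G_{ii}-1|\le2\varepsilon^2\Big\}$$

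has probability $1-o(1)$.

**Step 2: A latent index.** By partial fractions, there are constants $d_j$ such that

$$\chi(u):=\prod_{j=1}^k\frac{b_j(1-u)}{u+b_j}=1+\sum_{j=1}^kd_j\frac u{u+b_j}.$$

For small $c_1$ we can define positive numbers $\sigma_h$ and $\alpha_{hj}$ by

$$\sigma_h^2:=\frac12+h\delta,\qquad \alpha_{hj}^2:=\frac{1+b_j}{2k}+h\delta d_j.$$

Under hypothesis $h$, set

$$\beta:=\sum_{j=1}^k\alpha_{hj}w_j,\qquad f_i:=\langle x_i,\beta\rangle+\sigma_h\xi_i,$$

where the $\xi_i$ are independent standard normal variables.

Given $X$, the vector $Xw_j$ has covariance $G(G+b_jI)^{-1}$. Therefore

$$f\mid X\sim N(0,v_h(G)),\qquad v_h(u):=\sigma_h^2+\sum_{j=1}^k\alpha_{hj}^2\frac u{u+b_j}.$$

These functions satisfy $v_0(1)=1$ and $v_1-v_0=\delta\chi$. Moreover, $v_h\ge1/2$ and $|\chi(u)|\le|u-1|^k$ for $u\ge0$. Diagonalizing $G$, we find that on $\mathcal G$

$$\mathrm{KL}\big(N(0,v_1(G))\,\|\,N(0,v_0(G))\big)\le Cn\delta^2\varepsilon^{2k}=Cc_1^2.\tag{13}$$

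**Step 3: Treatments and outcomes.** With $q$ from Lemma 11, let

$$q_0:=q,\qquad q_1:=q+q_*\kappa_*\frac{2\delta}{1-2\delta}\,\psi_k,\qquad Q_h(u):=(h\delta+u)q_h(u)-\sigma_h^2q_h'(u).$$

Then

$$Q_1-Q_0=\delta(q_1-q_1')+u(q_1-q_0)-\tfrac12(q_1-q_0)'.$$

Both $q_1-q_0$ and $Q_1-Q_0$ are bounded by $C\delta$.

Both differences are also orthogonal to polynomials of degree less than $k$. For $q_1-q_0$ this holds by construction. For $Q_1-Q_0$, the identities (12) show that the coefficients of degree at most $k-2$ vanish. Since $[q_1]_k=q_*\{1+\kappa_*/(1-2\delta)\}$, they also give

$$[Q_1-Q_0]_{k-1}=-\delta\,\frac{q_*\kappa_*}{1-2\delta}+\frac12\,q_*\kappa_*\frac{2\delta}{1-2\delta}=0.$$

Given $f_i$, draw a label $J_i$ according to the following table, in which all functions are evaluated at $f_i$.

| $J_i$ | Probability $\omega_{hJ_i}$ | $(a_i,y_i^\circ)$ |
|---|---|---|
| $0$ | $1-q_h$ | $(0,0)$ |
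| $1$ | $q_0/3+(q_h-q_0)-(Q_h-Q_0)$ | $(1,0)$ |
| $2$ | $q_0/3+(Q_h-Q_0)$ | $(1,1)$ |
| $3$ | $q_0/3$ | $(1,\ 3Q_0/q_0-1)$ |

The probabilities sum to one, and they are bounded below when $c_1$ is small. Let $y_i$ be $y_i^\circ$ plus an independent standard normal variable. From the table,

$$\mathbf E[a_i\mid f_i]=q_h(f_i),\qquad \mathbf E[a_iy_i\mid f_i]=Q_h(f_i).$$

**Step 4: Membership in the model.** Given $W$, the observations are independent and identically distributed. Let $v:=\langle x,\beta\rangle$, and let $\xi$ be standard normal. Stein's identity $\mathbf E[\xi q_h(v+\sigma_h\xi)]=\sigma_h\mathbf Eq_h'(v+\sigma_h\xi)$ gives

$$\mathbf P(a=1\mid x)=\mathbf E_\xi\,q_h(v+\sigma_h\xi),$$

$$\mathbf E[ay\mid x]=\mathbf E_\xi\,Q_h(v+\sigma_h\xi)=(h\delta+v)\,\mathbf P(a=1\mid x).$$

Thus (1) and (2) hold with

$$m=0,\qquad \tau=\beta/\varsigma,\qquad \beta_1=\beta,\qquad \mu_1=h\delta,\qquad \beta_0=0,\qquad \mu_0=0,$$

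where $\varsigma^2:=\beta^T\Sigma\beta$. For small $c_1$, the link is smooth, increasing, and bounded away from $0$ and $1$.

Since $W^T\Sigma W\preceq I$, we have $\varsigma^2\le\sum_j\alpha_{hj}^2\le C$. Also $|y^\circ|\le C(1+|f|)$. Hence assumption 4 holds for large $M$. Assumption 1 was checked in Step 1.

For assumptions 2 and 3, note that $f\sim N(0,\varsigma^2+\sigma_h^2)$. Moreover, $s$ equals $\varsigma f/(\varsigma^2+\sigma_h^2)$ plus a centered Gaussian variable independent of $(f,a)$. It follows that $\mathbf E[as]=\varsigma\,\mathbf Eq_h'(f)$. For $j\ge3$, it also follows that $\kappa_{j,\ell}$ is $\{\varsigma/(\varsigma^2+\sigma_h^2)\}^j$ times the $j$-th cumulant of $f$ under $\mathbf P_\ell$.

These quantities are continuous in $(\varsigma^2,\delta)$. At $(1/2,0)$, Lemma 11 shows that $\mathbf E[as]$, $\kappa_{k,1}$ and $\kappa_{3,0}$ are all nonzero. Assumptions 2 and 3 therefore hold, for small $c_0$, on a fixed neighborhood of $(1/2,0)$.

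It remains to locate $\varsigma^2$. Given $W$, the variable $\|X\beta\|_2^2/n$ has the law of $\varsigma^2\chi_n^2/n$. Given $X\in\mathcal G$, the vector $X\beta$ is centered Gaussian with covariance $v_h(G)-\sigma_h^2I$. This matrix is within $C(\varepsilon+\delta)$ of $I/2$ in operator norm. Comparing the two descriptions gives

$$|\varsigma^2-1/2|\le C(\varepsilon+\delta)+o_p(1).$$

For large $C_0$ and small $c_1$, each prior thus assigns probability $1-o(1)$ to $\mathcal P_k$.

**Step 5: Indistinguishability.** The law of $X$ is the same under both hypotheses. Fix $X\in\mathcal G$. We pass from hypothesis $1$ to hypothesis $0$ in two moves.

First, replace $v_1(G)$ by $v_0(G)$, keeping the label probabilities $\omega_{1j}$. By (13), Pinsker's inequality and data processing, this changes the law of the data by at most $Cc_1$ in total variation.

Second, replace $\omega_{1j}$ by $\omega_{0j}$. We apply Lemma 12 with $B=I-v_0(G)^{-1}$. Since $v_0(1)=1$, Taylor's theorem gives

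$$\|B-v_0'(1)(G-I)\|_{\rm op}\le C\varepsilon^2.$$

On $\mathcal G$, and for large $C_0$, the conditions on $B$ follow. The conditions on the $\Delta_j$ were verified in Step 3. The observed pairs $(a_i,y_i)$ are obtained from $O$ by a randomization that does not depend on $h$. This move therefore costs at most $C\sqrt n\,\delta\varepsilon^k=Cc_1$.

The two marginal laws of the data are thus within $Cc_1+o(1)$ in total variation, which is at most $1/4$ for small $c_1$ and large $n$. For any estimator $\check\theta$, the two probabilities of $\{|\check\theta-h\delta|\ge\delta/2\}$ then sum to at least $3/4$. For large $n$, each prior puts mass at most $1/8$ outside $\mathcal P_k$. Consequently,

$$\sup_{\mathcal P_k}\mathbf P\big(|\check\theta-\theta|\ge\delta/2\big)\ge\frac14.$$

Since $\delta^2\asymp r_k(n,p)$, the theorem holds in this range.

**Step 6: The remaining dimensions.** If $p>n^{1+1/k}$, use the construction in dimension $\lfloor n^{1+1/k}\rfloor$ and append independent standard normal covariates. This preserves membership in $\mathcal P_k$ and adds no information. The separation $\delta$ is then of constant order.

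If $p<C_0n$, take $\Sigma=I$, $\pi=q$ and $y=\mu_1a+N(0,1)$, with $\mu_1\in\{0,n^{-1/2}\}$. By Lemma 11, both laws belong to $\mathcal P_k$ for small $c_0$ and large $M$. The Kullback–Leibler divergence between the two samples is at most $1/2$, so their total variation distance is at most $1/2$. The two-point bound gives the result, since $r_k(n,p)\asymp1/n$ in this range. ∎
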